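\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sH}{\mathcal H}
\newcommand{\dbar}{\overline\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}

\title{Non-Vanishing of $L^2$-Betti Numbers of Aspherical K\"ahler Manifolds via Plurisubharmonic Envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact aspherical K\"ahler manifold $X$ satisfies $\chi(K_X)>0$, and therefore has positive middle $L^2$-Betti number, unless its fundamental group has a non-trivial commensurated free abelian subgroup. Such a subgroup is known to force all $L^2$-Betti numbers to vanish, so the criterion is sharp. It is a converse to the Cheeger--Gromov vanishing theorem for K\"ahler manifolds, with no assumption of curvature, linearity or residual finiteness. The positivity statement extends to manifolds with a generically finite map to an aspherical K\"ahler manifold. As an application, we determine when the geometric genus of an aspherical K\"ahler manifold grows linearly along a cofinal tower of covers.
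\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

This paper concerns the existence of $L^2$-cohomology on coverings of compact K\"ahler manifolds. Since the work of DeGeorge and Wallach \cite{DW} on locally symmetric spaces, many theorems have shown that Betti numbers in a tower of covers can grow linearly only in the middle degree. Di Cerbo and Lombardi \cite{DL} prove this for the Albanese tower of a variety with semismall Albanese map, and they identify the limits in the middle degree with signed Euler characteristics. Singer's conjecture predicts the same concentration for the $L^2$-Betti numbers of an aspherical manifold. Statements of this kind leave open whether the remaining middle term is different from zero.

There is a classical obstruction. Gottlieb \cite{Got} showed that a closed aspherical manifold whose fundamental group has non-trivial center has zero Euler characteristic. By Cheeger and Gromov \cite{CG}, an infinite amenable normal subgroup forces all $L^2$-Betti numbers to vanish. Bader, Furman and Sauer \cite{BFS} extended this to commensurated subgroups. Here $H\leq\Gamma$ is \emph{commensurated} if $H\cap\gamma H\gamma^{-1}$ has finite index in $H$ for every $\gamma\in\Gamma$.

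In the other direction, the main tool has been Gromov's theorem \cite{Gro}. If the K\"ahler form of $X$ has a \emph{bounded} primitive on the universal cover $\widetilde X$, then $\chi(K_X)>0$ and $\widetilde X$ carries $L^2$ holomorphic forms of top degree. This covers the aspherical K\"ahler manifolds with word hyperbolic fundamental group, and it was extended to big and nef classes in \cite{BDET}. For primitives of linear growth, Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ} prove vanishing outside the middle degree, and Bei \cite{Bei} asks when the Euler characteristic is then zero. Deng and Wang \cite{DeW} prove $\chi(K_X)\geq0$ for projective manifolds with generically large linear fundamental group.

Our first result says that, for aspherical K\"ahler manifolds, the classical obstruction is the only one.

\begin{thm}\label{main1}
Let $X$ be a compact aspherical K\"ahler manifold of complex dimension $n\geq1$. The following are equivalent:
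\begin{itemize}
\item[(i)] $\pi_1(X)$ has no commensurated subgroup isomorphic to $\Z^k$ with $k\geq1$;
\item[(ii)] $\chi(K_X)>0$;
\item[(iii)] $\widetilde X$ carries a non-zero $L^2$ holomorphic $n$-form;
\item[(iv)] $b_n^{(2)}(\widetilde X)>0$.
\end{itemize}
If these conditions fail, then all the $L^2$-Betti numbers of $\widetilde X$ vanish.
\end{thm}

The new implication is (i)$\Rightarrow$(ii). The passage from (i) to (iv) has no Riemannian analogue: a product of two closed hyperbolic $3$-manifolds satisfies (i), and all of its $L^2$-Betti numbers vanish. For towers of finite covers, Theorem \ref{main1} gives the following alternative. We write $p_g=h^{n,0}$ for the geometric genus.

\begin{cor}\label{maincor1}
Let $X$ be as in Theorem \ref{main1}. Let $\pi_i\colon X_i\to X$ be the covers given by a nested sequence of finite index normal subgroups of $\pi_1(X)$ with trivial intersection. If $\pi_1(X)$ has no non-trivial abelian normal subgroup, then
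\[
\lim_{i\to\infty}\frac{p_g(X_i)}{\deg\pi_i}\;\geq\;\chi(K_X)\;\geq\;1 .
\]
Otherwise, $b_k(X_i)/\deg\pi_i\to0$ for every $k$.
\end{cor}

Both statements come from a theorem in which a more general map takes the place of the Albanese map. Following \cite{DDJ}, we call a compact K\"ahler manifold $(Y,\omega_Y)$ \emph{symplectically aspherical} if $\omega_Y$ is exact on the universal cover. Aspherical K\"ahler manifolds and their complex submanifolds are examples.

\begin{thm}\label{main2}
Let $f\colon X\to Y$ be a holomorphic map of compact K\"ahler manifolds which is generically finite onto its image, with $Y$ symplectically aspherical. Set $\Gamma=f_*\pi_1(X)$, and suppose that $\chi(K_X)=0$. Then for every finite set $\Sigma\subset\Gamma$ and every integer $q$ there is a finitely generated subgroup $N\leq\Gamma$, with at least $q$ elements, such that the conjugates $\sigma^{-1}N\sigma$, $\sigma\in\Sigma$, together generate a virtually nilpotent group.
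\end{thm}

\begin{cor}\label{maincor2}
Let $f\colon X\to Y$ be a holomorphic map of compact K\"ahler manifolds which is generically finite onto its image, and set $\Gamma=f_*\pi_1(X)$. Then $\chi(K_X)>0$ in each of the following cases:
\begin{itemize}
\item[(a)] $Y$ is aspherical, and $\Gamma$ has no commensurated subgroup $\Z^k$ with $k\geq1$;
\item[(b)] $Y$ is symplectically aspherical, and $\Gamma$ is acylindrically hyperbolic.
\end{itemize}
\end{cor}

The hypothesis on $\Gamma$ in (a) cannot be replaced by asking that $X$ be of general type. Ein and Lazarsfeld \cite{EL} construct a threefold of general type and maximal Albanese dimension with $\chi(K_X)=0$.

The proof of Theorem \ref{main2} takes place on the $\Gamma$-cover of $X$, with the form $\omega=f^*\omega_Y$. Section \ref{secindex} recalls Gromov's twist of the canonical bundle by a line bundle of curvature $\eps\omega$. If $\chi(K_X)=0$, the twisted Bergman kernel is spread over at least $c/\eps$ fundamental domains. In Sections \ref{secenv} and \ref{secconc} we show that it nevertheless concentrates where a certain $\omega$-plurisubharmonic envelope is not too close to zero. Section \ref{secpack} contains a packing estimate: on that region, a family of bounded $\omega$-plurisubharmonic functions can tell apart only few points. In Section \ref{secnil} we deduce that many elements of $\Gamma$, along with their conjugates, almost preserve one function on $\Gamma$ whose support has polynomial size. The finitary polynomial growth theorem of Breuillard, Green and Tao \cite{BGT} then gives nilpotency.

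The weight used in Section \ref{secconc} is in the tradition of Donnelly--Fefferman \cite{DF} and Berndtsson--Charpentier \cite{BC}. Our use of the comparison principle follows the capacity estimates of Bedford--Taylor \cite{BT} and Ko\l odziej \cite{Kolo}. The recent preprint \cite{OAI} also works with negative potentials and volumes of supports on coverings. It shows that, on any infinite Galois cover of a compact K\"ahler manifold, zero lies in the spectrum of the Laplacian on $(p,0)$-forms for some $p$. That statement holds for tori as well, so it does not give $L^2$ forms.

We neither use nor prove Singer's conjecture. The abelian subgroup that we find is shown to be normal only for residually finite groups. Finally, the exactness of $\omega$ on the cover is used in an essential way, and we do not treat arbitrary manifolds with large fundamental group.

\section{Twisted Bergman Kernels}\label{secindex}

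All manifolds are connected. Until the end of Section \ref{secnil} we fix a map $f\colon X\to Y$ and the group $\Gamma$ as in Theorem \ref{main2}, with $n=\dim X\geq1$. We do not yet assume that $\chi(K_X)=0$.

Let $M\to X$ be the Galois cover with group $\Gamma$ defined by $\ker f_*$. The map $f$ lifts to a proper $\Gamma$-equivariant map $M\to\widetilde Y$. We write $\omega$ both for $f^*\omega_Y$ and for its lift to $M$. This form is semipositive, and it is positive on a dense open set. Pulling back a primitive from $\widetilde Y$, we get a real $1$-form $\beta$ on $M$ such that $d\beta=\omega$ and $\gamma^*\beta-\beta$ is exact for all $\gamma\in\Gamma$.

Norms and volumes refer to the lift of a fixed K\"ahler metric on $X$. We fix a relatively compact Borel fundamental domain $D\subset M$ and a relatively compact open set $B\supset\overline D$. The letters $c,C$ denote positive constants that depend only on these data and may change from line to line. We set $dd^c=\frac{i}{2\pi}\partial\dbar$.

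For $0\leq\eps\leq1$, let $L_\eps$ be the trivial Hermitian line bundle on $M$ with the connection $d-2\pi i\eps\beta$. It is a holomorphic line bundle with Chern form $\eps\omega$. Each $\gamma\in\Gamma$ lifts to a unitary automorphism of $L_\eps$ preserving the connection, and the lift is unique up to a scalar.

Let $\sH_\eps$ be the Hilbert space of $L^2$ holomorphic sections of $K_M\otimes L_\eps$. Locally $\beta^{0,1}=\dbar b$, and these sections are products of $e^{2\pi i\eps b}$ with holomorphic $n$-forms. Hence the mean value inequality is uniform in $\eps$ and $\gamma$:
\begin{equation}\label{mean}
\sup_{\gamma D}|\alpha|^2\;\leq\; C\int_{\gamma B}|\alpha|^2\qquad(\alpha\in\sH_\eps).
\end{equation}
Let $\Pi_\eps(x,y)$ be the pointwise norm of the Bergman kernel of $\sH_\eps$. It is symmetric and invariant under the diagonal action of $\Gamma$, and it satisfies
\begin{equation}\label{kernel}
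\int_M\Pi_\eps(x,y)^2\,dy=\Pi_\eps(x,x),\qquad \Pi_\eps(x,y)^2\leq\Pi_\eps(x,x)\,\Pi_\eps(y,y).
\end{equation}
By definition, $h^{(2)}_{n,0}(M)=\int_D\Pi_0(x,x)\,dx$. Consider the polynomial
\[
P(\eps)\;=\;\int_X e^{\eps[\omega]}\,\mathrm{ch}(K_X)\,\mathrm{td}(X).
\]
It has degree $n$, and $P(0)=\chi(K_X)$. The next lemma is a standard consequence of Gromov's method.

\begin{lem}\label{index}
For $0<\eps\leq1$ we have $\int_D\Pi_\eps(x,x)\,dx=P(\eps)$. Moreover,
\[
0\;\leq\;\chi(K_X)\;\leq\; h^{(2)}_{n,0}(M).
\]
If $\chi(K_X)=0$, then $c\,\eps^n\leq P(\eps)\leq C\eps$ for all small $\eps>0$.
\end{lem}

\begin{proof}
We use the version of Atiyah's $L^2$-index theorem for line bundles with a projective action of $\Gamma$ (\cite[\S2.3]{Gro}; see also \cite[Chapter 8]{Bal}). It says that $P(\eps)$ is the alternating sum of the von Neumann dimensions of the spaces of $L^2$ harmonic $L_\eps$-valued $(n,j)$-forms. For $j>0$, the Bochner--Kodaira--Nakano inequality shows that such a form vanishes where $\omega$ is positive. By unique continuation it vanishes identically. This proves the formula.

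Thus $P\geq0$ on $(0,1]$, and the lowest non-zero coefficient of $P$ is positive. This gives $\chi(K_X)\geq0$ and the last assertion. By Montel's theorem and the local description of $\sH_\eps$, we have $\limsup_{\eps\to0}\Pi_\eps(x,x)\leq\Pi_0(x,x)$. These functions are uniformly bounded by \eqref{mean}, so Fatou's lemma gives $P(0)\leq h^{(2)}_{n,0}(M)$.
\end{proof}

We will use the following case of the $L^2$ existence theorem on complete K\"ahler manifolds \cite[Th\'eor\`eme 5.1]{Dem}. A function is \emph{quasi-psh} if it is locally the sum of a plurisubharmonic function and a smooth one.

\begin{thm}[H\"ormander, Demailly]\label{hormander}
Let $\psi$ be a quasi-psh function on $M$, and let $\xi$ be a $(1,0)$-form with $L^2_{\rm loc}$ coefficients such that $\eps\omega+dd^c\psi\geq\frac{i}{2\pi}\xi\wedge\overline\xi$. Let $\zeta$ be a locally bounded $L_\eps$-valued $(n,0)$-form such that $\overline\xi\wedge\zeta$ is $\dbar$-closed and $\int_M|\zeta|^2e^{-\psi}<\infty$. Then there is an $L_\eps$-valued $(n,0)$-form $\eta$ with
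\[
\dbar\eta=\overline\xi\wedge\zeta,\qquad\int_M|\eta|^2e^{-\psi}\;\leq\;\int_M|\zeta|^2e^{-\psi}.
\]
\end{thm}

\section{Plurisubharmonic Envelopes on the Cover}\label{secenv}

A quasi-psh function $v$ on $M$ is \emph{$\omega$-psh} if $\omega_v=\omega+dd^cv\geq0$. Since $\omega\geq0$, the function $\lambda v$ is then $\omega$-psh for $0\leq\lambda\leq1$, and $\omega_{\lambda v}\geq\lambda\omega_v$. For bounded $v$, the measure $\omega_v^n$ is taken in the sense of Bedford and Taylor. We refer to \cite{BT,GZ} for its basic properties.

We recall the comparison principle. If $v,w$ are bounded $\omega$-psh functions and $\{v<w\}$ is relatively compact, then
\begin{equation}\label{comparison}
\int_{\{v<w\}}\omega_w^n\;\leq\;\int_{\{v<w\}}\omega_v^n .
\end{equation}
Indeed, for $\delta>0$ the function $\max(v,w-\delta)$ equals $v$ outside a compact set. By Stokes' theorem, the two functions have the same Monge--Amp\`ere mass on a relatively compact neighborhood of that set. Locality in the plurifine topology then gives $\int_{\{v<w-\delta\}}\omega_w^n\leq\int_{\{v\leq w-\delta\}}\omega_v^n$, and we let $\delta\to0$.

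\begin{defn}
For a relatively compact Borel set $E\subset M$ and $t>0$, let $u_{E,t}$ be the upper semicontinuous regularization of
\[
\sup\{\,v \mid v\text{ is $\omega$-psh},\ v\leq0\text{ on }M,\ v\leq-t\text{ on }E\,\}.
\]
For such an envelope $u$ we put $\mass(u)=\int_{\{u<0\}}\omega_u^n$. We abbreviate $u_t=u_{B,t}$.
\end{defn}

\begin{lem}\label{envelope}
The envelope $u=u_{E,t}$ has the following properties.
\begin{itemize}
\item[(i)] It is $\omega$-psh with compact support, and $-t\leq u\leq0$. It equals $-t$ almost everywhere on $E$, and everywhere on $E$ if $E$ is open.
\item[(ii)] We have $\mass(u)\leq\int_{\overline E}\omega_u^n$.
\item[(iii)] If $w$ is $\omega$-psh with $-s\leq w\leq0$, and $0<h\leq s$, then
\[
\int_{\{u<-h\}}\omega_w^n\;\leq\;(s/h)^n\mass(u).
\]
\end{itemize}
\end{lem}

\begin{proof}
In (i), only the compactness of the support is not standard. The cover $\widetilde Y$ has a smooth exhaustion function $\varrho\geq0$ with bounded gradient and Hessian. Take a smooth function $\theta\leq0$ equal to $-1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $R$, the function $t\,\theta(\varrho/R)$ is $\omega_Y$-psh. Its pull-back to $M$ is then a compactly supported competitor in the definition of $u$.

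By the usual balayage argument \cite[\S9]{BT}, the measure $\omega_u^n$ vanishes on the open set $\{u<0\}\setminus\overline E$. This gives (ii).

For (iii), set $w'=(h/s)w$. Then $\{u<-h\}\subset\{u<w'\}\subset\{u<0\}$ and $\omega_{w'}\geq(h/s)\omega_w$, so \eqref{comparison} applies.
\end{proof}

\begin{lem}\label{volume}
Let $t\geq1$. Then $0<\mass(u_t)\leq Ct^n$, and at most $Ct^n$ elements $\gamma\in\Gamma$ satisfy $u_t<0$ on $\gamma B$.
\end{lem}

\begin{proof}
By \eqref{comparison}, Lemma \ref{envelope}(ii) and the Chern--Levine--Nirenberg inequality,
\[
0\;<\;\int_{\{u_t<0\}}\omega^n\;\leq\;\mass(u_t)\;\leq\; t^n\int_{\overline B}\omega_{u_t/t}^n\;\leq\; Ct^n .
\]
The sets $\gamma D$ are disjoint, and $\int_{\gamma D}\omega^n=\int_X\omega^n>0$. The second claim follows.
\end{proof}

\begin{lem}\label{skoda}
Let $v\leq0$ be $\omega$-psh on $M$. If $\gamma\in\Gamma$, $h\geq1$ and $\max_{\gamma\overline B}v\geq-h$, then
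\[
\vol\big(\gamma B\cap\{v\leq-s\}\big)\;\leq\; Ce^{-cs/h}\qquad\text{for all } s\geq0.
\]
\end{lem}

\begin{proof}
The $\omega$-psh functions $w\leq0$ with $\max_{\overline B}w\geq-1$ form a bounded family in $L^1_{\rm loc}(M)$, because $M$ is connected. By \cite[4.4.5]{Hor}, applied in finitely many charts, they satisfy $\int_Be^{-cw}\leq C$. Take $w=(v\circ\gamma)/h$.
\end{proof}

The envelopes define subsets of $\Gamma$ whose products we can control. For $1\leq q\leq t$, set
\[
A(t,q)\;=\;\{\,a\in\Gamma\mid u_t\leq-t/q\ \text{ on }\ aB\cup a^{-1}B\,\}.
\]
This is a finite symmetric set containing the identity.

\begin{lem}\label{propagation}
\begin{itemize}
\item[(i)] Let $v\leq0$ be $\omega$-psh, and suppose that $v\leq-s$ on $\gamma B$, where $s\geq t$. Then $v\leq-s/q$ on $\gamma aB$ for all $a\in A(t,q)$.
\item[(ii)] For each $a\in\Gamma$ there is $q_0$ such that $a\in A(t,q)$ whenever $t\geq q\geq q_0$.
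\end{itemize}
\end{lem}

\begin{proof}
For (i), the function $(t/s)\,v\circ\gamma$ is a competitor in the definition of $u_t$. Hence $v\circ\gamma\leq(s/t)u_t$.

For (ii), the function $w=(q/t)u_t$ is $\omega$-psh and equals $-q$ on $B$. If $w>-1$ at some point of $aB\cup a^{-1}B$, then $\int_B|w|$ is bounded in terms of $a$, as in the previous proof. This bounds $q$.
\end{proof}

\section{Concentration of the Bergman Kernel}\label{secconc}

The hypothesis $\chi(K_X)=0$ enters the proof of Theorem \ref{main2} only through the following proposition. Both bounds for $P$ in Lemma \ref{index} are needed. The lower bound confines the Bergman kernel to $A(t,q)$, and the upper bound forces it to spread out.

\begin{prop}\label{large}
Suppose that $\chi(K_X)=0$. Fix an integer $\ell\geq2$ and set $t=q^\ell$. Then $|A(t,q)|\geq t^{1/2}$ for all sufficiently large $q$.
\end{prop}

\begin{proof}
Set $\eps=t^{-2/3}$, $\Pi=\Pi_\eps$ and $P=P(\eps)$. For $\kappa\in[q^{1/4},q^{1/2}]$, put $\varphi=\kappa u_t/t$. For large $q$ we have
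\[
-\kappa\leq\varphi\leq0,\qquad\varphi=-\kappa\leq-2\ \text{ on }B,\qquad dd^c\varphi\geq-\tfrac12\eps\omega .
\]
As $\varphi$ is bounded and quasi-psh, its gradient lies in $L^2_{\rm loc}$. The weight $\psi=\varphi+e^\varphi$ satisfies
\begin{equation}\label{weight}
\eps\omega+dd^c\psi\;\geq\;\tfrac{i}{2\pi}\,e^\varphi\,\partial\varphi\wedge\dbar\varphi .
\end{equation}
For smooth $\varphi$ this follows from $1+e^\varphi\leq2$, and the general case follows by local regularization.

For $x\in D$, let $\alpha_x\in\sH_\eps$ represent evaluation at $x$ against a unit vector. Thus $|\alpha_x(y)|=\Pi(x,y)$, and $|\langle\alpha,\alpha_x\rangle|=|\alpha(x)|$ for all $\alpha\in\sH_\eps$. Set
\[
J_\kappa(x)\;=\;\int_{\{-2<\varphi<-1\}}\Pi(x,y)^2\,dy .
\]
Fix a smooth function $\theta\colon\R\to[0,1]$ which is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. By \eqref{weight}, Theorem \ref{hormander} applies with $\xi=e^{\varphi/2}\partial\varphi$ and $\zeta=\theta'(\varphi)e^{-\varphi/2}\alpha_x$. It gives $\eta$ with
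\[
\dbar\eta=\dbar\big(\theta(\varphi)\alpha_x\big),\qquad\int_M|\eta|^2e^{-\psi}\leq CJ_\kappa(x).
\]
Since $\psi\leq1$ on $M$ and $\psi\leq1-\kappa$ on $B$, we obtain
\[
\|\eta\|^2\leq CJ_\kappa(x),\qquad\int_B|\eta|^2\leq Ce^{-\kappa}J_\kappa(x).
\]
The section $\alpha=\theta(\varphi)\alpha_x-\eta$ belongs to $\sH_\eps$ and equals $-\eta$ on $B$. Using \eqref{mean} to bound $|\alpha(x)|$, we find
\begin{align*}
\int_{\{\varphi\geq-1\}}\Pi(x,y)^2\,dy\;&\leq\;\langle\theta(\varphi)\alpha_x,\alpha_x\rangle\;\leq\;|\alpha(x)|+\|\eta\|\,\|\alpha_x\|\\
&\leq\; CJ_\kappa(x)^{1/2}\big(e^{-\kappa/2}+\Pi(x,x)^{1/2}\big).
\end{align*}
For large $q$ we have $e^{-\kappa}\leq c\,\eps^n\leq P$. Integration over $D$ and the Cauchy--Schwarz inequality therefore give
\[
\int_D\int_{\{\varphi\geq-1\}}\Pi(x,y)^2\,dy\,dx\;\leq\; C\Big(P\int_DJ_\kappa\Big)^{1/2}.
\]
Let $\kappa$ run through the powers of $2$ in $[q^{1/4},q^{1/2}]$. The shells $\{-2t/\kappa<u_t<-t/\kappa\}$ are disjoint, so the integrals $\int_DJ_\kappa$ add up to at most $P$. One of them is at most $CP/\log q$, and we fix this $\kappa$. Then
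\begin{equation}\label{outer}
\int_D\int_{\{\varphi\geq-1\}}\Pi(x,y)^2\,dy\,dx\;\leq\;\frac{CP}{\sqrt{\log q}} .
\end{equation}

Next, let $A'=\{a\in\Gamma\mid u_t\leq-t/q\text{ on }aB\}$. If $a\notin A'$, then Lemma \ref{skoda} with $h=t/q$ and $s=t/\kappa$ shows that $aB\cap\{\varphi<-1\}$ has volume at most $Ce^{-c\sqrt q}$. The sets $aB$ have bounded overlap, so \eqref{mean} yields
\begin{equation}\label{thin}
\sum_{a\notin A'}\int_{aD\cap\{\varphi<-1\}}\Pi(x,y)^2\,dy\;\leq\; Ce^{-c\sqrt q}\,\Pi(x,x).
\end{equation}

Finally, define
\[
\mu(a)\;=\;\frac1P\int_D\int_{aD}\Pi(x,y)^2\,dy\,dx .
\]
By \eqref{kernel} and Lemma \ref{index}, this is a probability measure on $\Gamma$ with $\mu(a)\leq P\leq C\eps$. The symmetry and invariance of $\Pi$ give $\mu(a)=\mu(a^{-1})$. By \eqref{outer} and \eqref{thin}, $\mu(A')\to1$ as $q\to\infty$. Hence $A(t,q)=A'\cap(A')^{-1}$ has measure at least $1/2$ for large $q$, and so it has at least $c/\eps=c\,t^{2/3}$ elements.
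\end{proof}

\section{A Packing Estimate}\label{secpack}

We now bound the number of essentially different values taken by $k$ bounded $\omega$-psh functions on a sublevel set of $u_s$. The bound is polynomial in $k$ and in the precision. It does not depend on $s$, although the sublevel set may be very large.

\begin{defn}
Let $F=(F_1,\dots,F_k)\colon M\to[0,1]^k$ be a Borel map, and let $r,\tau\in(0,1)$. A point $p\in[0,1]^k$ is \emph{heavy} if $p_1\leq1-3r$ and
\[
\vol\big(\gamma B\cap\{|F-p|<r\}\big)\geq\tau\quad\text{for some }\gamma\in\Gamma .
\]
Here $|\cdot|$ is the Euclidean norm.
\end{defn}

\begin{prop}\label{packing}
There is a constant $C_0\geq1$ with the following property. Set $Q=C_0k/(r^2\tau)$, and let $s\geq Q$. Suppose that each $sF_i$ is $\omega$-psh, and that $F_1=1+u_s/s$. Then any set of heavy points with mutual distances at least $4r$ has at most $(2Q/r)^n$ elements.
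\end{prop}

\begin{proof}
Put $\lambda=s/(4k)$, and for $p\in[0,1]^k$ define
\[
\psi=\lambda|F|^2,\qquad\psi_p=\lambda\big(2\langle F,p\rangle-|p|^2\big).
\]
We have $dd^cF_i\geq-\omega/s$. As $0\leq F_i\leq1$, we also have $dd^cF_i^2\geq-2\omega/s$. Hence
\[
dd^c\psi\geq-\tfrac12\omega,\qquad dd^c\psi_p\geq-\tfrac12\omega,\qquad\psi-\psi_p=\lambda|F-p|^2 .
\]
Since $0\leq\psi\leq s$, Lemma \ref{envelope}(iii) with $w=\psi-s$ gives
\begin{equation}\label{total}
\int_{\{u_s<-rs\}}\omega_\psi^n\;\leq\; r^{-n}\mass(u_s).
\end{equation}

For a heavy point $p$, let $U_p=\{|F-p|<2r\}$. On this set $F_1<1-r$, so $U_p\subset\{u_s<-rs\}$. In particular, $U_p$ is relatively compact. We claim that
\begin{equation}\label{cell}
\int_{U_p}\omega_\psi^n\;\geq\;(2Q)^{-n}\mass(u_s).
\end{equation}
The sets $U_p$ attached to $4r$-separated points are disjoint, and $\mass(u_s)>0$. Thus \eqref{total} and \eqref{cell} imply the proposition.

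To prove the claim, choose $\gamma$ and a compact set $E\subset\gamma B\cap\{|F-p|<r\}$ with $\vol(E)\geq\tau/2$. Set
\[
v=u_{E,\lambda r^2},\qquad w=\psi_p+4\lambda r^2+\tfrac12v .
\]
Then $\omega_w\geq\frac12\omega_v$. Since $-\lambda r^2\leq v\leq0$, we have $E\subset\{\psi<w\}\subset U_p$. By Lemma \ref{envelope}(ii) and \eqref{comparison},
\begin{equation}\label{cell1}
2^{-n}\mass(v)\;\leq\;\int_{\{\psi<w\}}\omega_w^n\;\leq\;\int_{U_p}\omega_\psi^n .
\end{equation}
Let $h=s/Q\geq1$. If $\max_{\gamma\overline B}v\geq-h$, then Lemma \ref{skoda} would give
\[
\frac\tau2\;\leq\; Ce^{-c\lambda r^2/h}\;=\;Ce^{-cC_0/(4\tau)}\;\leq\;\frac{4C\tau}{cC_0}.
\]
We choose $C_0$ so large that this is false. Then $v<-h$ on $\gamma\overline B$. Now apply Lemma \ref{envelope}(ii) to $u_s$, and Lemma \ref{envelope}(iii) to $v$ and the translate $u_s\circ\gamma^{-1}$:
\[
\mass(u_s)\;\leq\;\int_{\gamma\overline B}\omega^n_{u_s\circ\gamma^{-1}}\;\leq\; Q^n\mass(v).
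\]
Together with \eqref{cell1}, this proves \eqref{cell}.
\end{proof}

Most values of $F$ satisfy the volume condition in the definition of a heavy point. To state this, fix a coordinate ball of radius $3$ contained in $B$, and let $\Delta$ be the concentric ball of radius $1$. Random points of $\Delta$ are drawn from the normalized Lebesgue measure.

\begin{lem}\label{typical}
There is a constant $c_0\in(0,1)$ with the following property. Let $F\colon M\to[0,1]^k$ have $\omega$-psh components, let $\gamma\in\Gamma$, and let $r,\rho\in(0,1)$. Then, with probability at least $1-Ck\rho/r$, a random point $y\in\Delta$ satisfies
\[
\vol\big(\gamma B\cap\{|F-F(\gamma y)|<r\}\big)\;\geq\; c_0\rho^{2n}.
\]
\end{lem}

\begin{proof}
The functions $F_i\circ\gamma$ are $\omega$-psh with values in $[0,1]$, so their gradients are uniformly bounded in $L^1(2\Delta)$. Hence, for $|z|<\rho$, the expectation of $|F(\gamma(y+z))-F(\gamma y)|$ is at most $Ck\rho$. If the stated inequality fails at $y$ and $c_0$ is small enough, then this difference is at least $r$ on at least half of the ball $\{|z|<\rho\}$. We conclude by averaging over $z$ and applying Markov's inequality.
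\end{proof}

\section{Nilpotent Subgroups of the Deck Group}\label{secnil}

The group-theoretic input is \cite[Theorem 1.13]{BGT}.

\begin{thm}[Breuillard--Green--Tao]\label{bgt}
For every $d>0$ there is $q_0(d)$ with the following property. Let $G$ be a group generated by a finite symmetric set $S$ containing the identity. If $|S^q|\leq q^d|S|$ for some integer $q\geq q_0(d)$, then $G$ is virtually nilpotent.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that $1\in\Sigma$. It is enough to treat all sufficiently large integers $q$. Define
\[
\delta=q^{-7n-2},\qquad r=\frac\delta8,\qquad k=\delta^{-2}+1,\qquad\rho=\frac{r}{kq},\qquad\tau=c_0\rho^{2n},
\]
and let $Q$ be as in Proposition \ref{packing}. There is an integer $m$, depending only on $n$, such that $Q\leq(2Q/r)^n\leq q^m$ for large $q$. Fix a multiple $\ell$ of $3$ with $\ell\geq2m|\Sigma|+4$, and set
\[
t=q^\ell,\qquad A=A(t,q).
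\]
For large $q$ we have $\Sigma\subset A$ by Lemma \ref{propagation}(ii), and $|A|\geq q^{\ell/2}$ by Proposition \ref{large}.

\medskip\noindent\emph{Step 1: choice of a level.}
For $0\leq j\leq\ell$, let
\[
E_j=\{\,\gamma\in\Gamma\mid u_{t^2}\leq-t^2q^{-j}\text{ on }\gamma B\,\}.
\]
We have $1\in E_0$. Lemma \ref{propagation}(i) gives $E_jA\subset E_{j+1}$, and Lemma \ref{volume} gives $|E_\ell|\leq Ct^{2n}$. Hence there is $j\leq\ell-3$ such that
\begin{equation}\label{level}
|E_{j+3}|\;\leq\;(Ct^{2n})^{3/\ell}\,|E_j|\;\leq\; q^{7n}|E_j| .
\end{equation}
Fix this $j$, and put
\[
Z=E_{j+3},\qquad s=t^2q^{-j}\geq tq^3,\qquad g=\max(1+u_{t^2}/s,\,0).
\]
The function $g$ takes values in $[0,1]$ and vanishes on $\gamma B$ for $\gamma\in E_j$. The function $sg$ is $\omega$-psh. Both $Z$ and $A^2$ lie in $E_\ell$, so their sizes are polynomial in $q$.

\medskip\noindent\emph{Step 2: sampling.}
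Choose $y\in\Delta$ and $z_2,\dots,z_k\in Z$ independently and uniformly at random, and set
\[
F=\big(1+u_s/s,\ g\circ z_2,\ \dots,\ g\circ z_k\big).
\]
This map satisfies the hypotheses of Proposition \ref{packing}. We claim that each of the following events has probability tending to $1$ as $q\to\infty$.
\begin{itemize}
\item[(a)] For all $\gamma\in ZA^2\setminus E_{j+1}$ we have $g(\gamma y)\geq1/2$.
\item[(b)] For all $b,b'\in A^2$ with $|F(by)-F(b'y)|\leq\delta$ we have
\[
\sum_{z\in Z}|g(zby)-g(zb'y)|\;\leq\;2\delta|Z| .
\]
\item[(c)] For at least half of the elements $a\in A$, all the points $F(a\sigma y)$ with $\sigma\in\Sigma$ are heavy.
\end{itemize}

For (a), apply Lemma \ref{skoda} to $u_{t^2}$ with $h=s/q$. A given $\gamma\notin E_{j+1}$ violates the inequality with probability at most $Ce^{-cq}$, and there are polynomially many $\gamma$ to consider.

For (b), fix $y$ and a pair $b,b'$ for which the sum exceeds $2\delta|Z|$. Each term is at most $1$, so more than $\delta|Z|$ terms exceed $\delta$. If $|F(by)-F(b'y)|\leq\delta$, then none of these terms was sampled. This has probability at most $(1-\delta)^{k-1}\leq e^{-1/\delta}$, and there are polynomially many pairs.

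For (c), note that $a\sigma\in A^2$. Two applications of Lemma \ref{propagation}(i) give $u_s\leq-s/q^2$ on $a\sigma B$. Thus $F_1(a\sigma y)\leq1-q^{-2}\leq1-3r$. For fixed $z_2,\dots,z_k$, Lemma \ref{typical} now shows that $F(a\sigma y)$ is heavy with probability at least $1-C/q$. By Markov's inequality, (c) fails with probability at most $2C|\Sigma|/q$.

We fix a choice for which (a), (b) and (c) hold.

\medskip\noindent\emph{Step 3: pigeonhole.}
Take a maximal set of heavy points with mutual distances at least $4r$. By Proposition \ref{packing} it has at most $q^m$ elements, and every heavy point lies within $4r$ of one of them. To each $a$ as in (c) assign such a point for every $F(a\sigma y)$, $\sigma\in\Sigma$. There are at most $q^{m|\Sigma|}$ possible assignments. We obtain a subset $A_1\subset A$ with
\[
|A_1|\;\geq\;\tfrac12\,q^{\ell/2-m|\Sigma|}\;\geq\; q
\]
such that
\begin{equation}\label{close}
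|F(a\sigma y)-F(a'\sigma y)|\;\leq\;8r=\delta\qquad(a,a'\in A_1,\ \sigma\in\Sigma).
\end{equation}

\medskip\noindent\emph{Step 4: an almost invariant function.}
Define $\Phi\colon\Gamma\to[0,1]$ by
\[
\Phi(\gamma)=\begin{cases}\max\big(1-2g(\gamma y),\,0\big)&\text{if }\gamma\in E_{j+1},\\ 0&\text{otherwise.}\end{cases}
\]
It equals $1$ on $E_j$, so $\|\Phi\|_1\geq q^{-7n}|Z|$ by \eqref{level}. For $h\in\Gamma$, set
\[
\nu(h)=\frac1{\|\Phi\|_1}\sum_{z\in\Gamma}|\Phi(zh)-\Phi(z)| .
\]
The triangle inequality gives $\nu(hh')\leq\nu(h)+\nu(h')$.

Let $b\in A^2$. Since $A$ is symmetric, we have $E_{j+1}b^{-1}\subset Z$, so $\Phi(zb)=0$ for $z\notin Z$. For $z\in Z$, property (a) shows that $\Phi(zb)=\max(1-2g(zby),0)$. Now take $b=a\sigma$ and $b'=a'\sigma$ as in \eqref{close}. Property (b) gives
\[
\sum_{z\in\Gamma}|\Phi(zb)-\Phi(zb')|\;\leq\;4\delta|Z|\;\leq\;4q^{-2}\|\Phi\|_1 .
\]
This says that $\nu(b^{-1}b')\leq4q^{-2}$. Hence $\nu\leq4q^{-2}$ on the set
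\[
S=\{\,\sigma^{-1}a^{-1}a'\sigma\mid a,a'\in A_1,\ \sigma\in\Sigma\,\},
\]
which is finite and symmetric and contains the identity.

Every $h\in S^q$ satisfies $\nu(h)\leq4/q<2$. The supports of $\Phi$ and of its right translate by $h$ must then meet, so $h\in E_{j+1}^{-1}E_{j+1}$. Therefore
\[
|S^q|\;\leq\;|E_{j+1}|^2\;\leq\; Ct^{4n}\;\leq\; q^{5n\ell}.
\]
The exponent $5n\ell$ does not depend on $q$. By Theorem \ref{bgt}, the group $\langle S\rangle$ is virtually nilpotent for large $q$. Let $N$ be generated by the elements $a^{-1}a'$ with $a,a'\in A_1$. It has at least $q$ elements, and its conjugates $\sigma^{-1}N\sigma$ generate $\langle S\rangle$.
\end{proof}

\section{Applications to $L^2$-Cohomology and to Towers of Covers}\label{secappl}

\begin{proof}[Proof of Corollary \ref{maincor2}]
The case of a point is trivial. By Lemma \ref{index}, it suffices to rule out $\chi(K_X)=0$, so we assume this equality.

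(a) The group $\Gamma\leq\pi_1(Y)$ is finitely generated and torsion free, of cohomological dimension at most $d=2\dim Y$. Let $\Sigma_0$ be a finite symmetric generating set containing the identity. Apply Theorem \ref{main2} with $\Sigma=\Sigma_0^d$ and $q=2$, and set
\[
N_i=\langle\,\sigma^{-1}N\sigma\mid\sigma\in\Sigma_0^i\,\rangle\qquad(0\leq i\leq d).
\]
These $d+1$ groups form an increasing chain. They are infinite, finitely generated and virtually nilpotent, so their Hirsch lengths lie between $1$ and $d$. Two consecutive ones, say $N_i$ and $N_{i+1}$, have the same Hirsch length. For $\sigma\in\Sigma_0$, both $N_i$ and $\sigma^{-1}N_i\sigma$ then have finite index in $N_{i+1}$. Hence $N_i$ is commensurated in $\Gamma$.

Let $N'\leq N_i$ be a nilpotent subgroup of finite index. Its center $H$ is isomorphic to $\Z^k$ with $k\geq1$. Roots are unique in a torsion free nilpotent group, so the center of any finite index subgroup $N''\leq N'$ is $H\cap N''$. Applying this to $N''=N'\cap\gamma N'\gamma^{-1}$, inside both $N'$ and $\gamma N'\gamma^{-1}$, we see that $H$ is commensurated. This contradicts the hypothesis.

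(b) Let $\Gamma$ act acylindrically and non-elementarily on a geodesic hyperbolic space. There is $e>0$ such that every subgroup with bounded orbits has an orbit of diameter at most $e$. By acylindricity, there are $R$ and $m$ such that at most $m$ elements move each of two points at distance $\geq R$ by at most $e$. Choose independent loxodromic elements $h_1,h_2$, with $h_1$ of translation length at least $R$. If $N'\leq\Gamma$ and $\langle N',h_1^{-1}N'h_1\rangle$ has bounded orbits, then $N'$ moves some pair $o,h_1o$ by at most $e$. Hence $|N'|\leq m$.

Apply Theorem \ref{main2} with $\Sigma=\{1,h_1,h_2\}$ and $q=4m+1$. Let $G$ be the virtually nilpotent group generated by the three conjugates of $N$. By the previous paragraph, $G$ has unbounded orbits. By \cite[Theorem 1.1]{Os}, it is virtually cyclic and contains a loxodromic element. So it has a finite normal subgroup $W$ whose quotient is infinite cyclic or infinite dihedral.

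If $N$ were finite, then $N'=N\cap W\cap h_1Wh_1^{-1}$ would have index at most $4$ in $N$. Both $N'$ and $h_1^{-1}N'h_1$ lie in $W$, so this would give $|N|\leq4m$. Hence $N$ is infinite, and its three conjugates have finite index in $G$. Then $h_1$ and $h_2$ both preserve the pair of limit points of $G$, which contradicts their independence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Corollary \ref{maincor2}(a), applied to the identity map, gives (i)$\Rightarrow$(ii). Lemma \ref{index} gives (ii)$\Rightarrow$(iii). An $L^2$ holomorphic $n$-form is harmonic, so (iii)$\Rightarrow$(iv).

Suppose that (i) fails. The $L^2$-Betti numbers of $\Z^k$ all vanish. By \cite[Corollary 1.4]{BFS}, this vanishing passes from a commensurated subgroup to the ambient group. As $X$ is aspherical, all the $L^2$-Betti numbers of $\widetilde X$ vanish, and in particular (iv) fails.
\end{proof}

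\begin{proof}[Proof of Corollary \ref{maincor1}]
By L\"uck's theorem \cite{Lu}, the normalized Betti numbers of the $X_i$ converge to the $L^2$-Betti numbers of $\widetilde X$. The group $\Gamma=\pi_1(X)$ is torsion free. If it has a non-trivial abelian normal subgroup, these limits are therefore zero by \cite{CG}.

Assume that there is no such subgroup. We check condition (i) by an argument from \cite{CKRW}. Let $H$ be an infinite commensurated abelian subgroup, and let $\overline H$ be its closure in the profinite topology of $\Gamma$. This closure is commensurated, and it is abelian because $\Gamma$ is residually finite. For $\sigma$ in a finite symmetric generating set, $\overline H\cap\sigma\overline H\sigma^{-1}$ is closed and of finite index in $\overline H$, hence open in it. So there is a finite index normal subgroup $\Gamma_0$ of $\Gamma$ with $\overline H\cap\Gamma_0\subset\sigma\overline H\sigma^{-1}$ for all these $\sigma$. Then $\overline H\cap\Gamma_0$ is an infinite abelian normal subgroup, a contradiction.

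Theorem \ref{main1} and Lemma \ref{index} now give $h^{(2)}_{n,0}(\widetilde X)\geq\chi(K_X)\geq1$. By Kazhdan's inequality (see \cite[\S6]{DL}), the upper limit of each $h^{p,n-p}(X_i)/\deg\pi_i$ is at most $h^{(2)}_{p,n-p}(\widetilde X)$. The sum over $p$ converges to the sum of these bounds, so every term converges to its bound. The case $p=n$ is the assertion.
\end{proof}

\begin{rem}
Suppose that $X$ satisfies the conditions of Theorem \ref{main1}. Its universal cover contains no compact subvariety of positive dimension. The existence of an $L^2$ holomorphic $n$-form therefore implies that $X$ is projective and of general type, by \cite[Corollary 13.10]{Kol} (\emph{cf}. the proof of \cite[Theorem 4.1]{BDET}).

If in addition $X$ satisfies Singer's conjecture, then
\[
(-1)^n\chi_{\rm top}(X)\;=\;b_n^{(2)}(\widetilde X)\;\geq\;2\chi(K_X)\;\geq\;2 .
\]
For the aspherical manifolds treated in \cite{CX,JZ}, the Euler characteristic is thus zero exactly when the fundamental group has a non-trivial commensurated free abelian subgroup. This answers the question of \cite{Bei} in the aspherical case.
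\end{rem}

\end{document}
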